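\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\hh}{\mathsf h}
\begin{document}
\title{An Arithmetic Law for the Capacity Gap of Three User Gaussian Interference Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every fully connected real three user Gaussian interference channel and every power $P$, we determine up to constant factors how far the sum capacity falls below $\frac34\log P$. The answer is an explicit Diophantine quantity. There is no symmetry assumption and no outage set, and the constants depend only on the range of magnitudes of the gains. In particular, the gap is bounded in $P$ exactly when the cycle ratio of the cross gains is algebraic and the normalized direct gains satisfy a Liouville inequality over the field it generates. For every fully connected $K$ user channel, we also determine the shortfall from $K/2$ degrees of freedom up to a factor depending only on $K$.
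\end{abstract}

\section{Introduction}
The capacity of the two user Gaussian interference channel (IC) is known to within one bit for all gains and powers \cite{ETW}. Nothing comparable is known for three users. Sridharan, Jafarian, Vishwanath, Jafar and Shamai \cite{SJVJS} showed that layered lattice codes can exceed one degree of freedom when a certain cycle ratio of the cross gains is rational, and suggested that alignment of this kind may be optimal. The outer bound of $K/2$ degrees of freedom \cite{HN} is attained for varying gains \cite{CJ} and for almost all fixed gains \cite{MGMK}, but not for nonzero rational gains \cite{EO}. Further conditions appear in \cite{WSV,SB}. The algebraic condition of \cite{GSJBS} is shown there to be sufficient for all channels and necessary for almost all.

These results leave an unspecified error $o(\log P)$. Whether it can be made constant for three users was already raised in \cite{CJ}. The closest work at finite power concerns integer cross gains \cite{OE}, the symmetric IC \cite{OEN} and the X channel \cite{NM}. The last two papers obtain a constant gap outside an outage set of gains. They do not treat the general three user IC, where a cycle of alignment constraints must be closed.

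In this paper we determine the order of the gap $\frac34\log P-C_{sum}$ for all nonzero gains and all powers. It is the sum of three terms. The first is the price of closing the cycle. The second arises when a direct gain is close to a simple rational function of the cycle ratio. The third arises when the cycle ratio is nearly algebraic, which forces every good code to repeat itself across signal levels.

The converse applies to arbitrary codes. Sumset inequalities were brought to this problem in \cite{EO,WSV}, and our first step is a finite power form of the entropy balancing in \cite{GSJBS}. Our main inequality is an entropy bound on sums of dilates in the spirit of \cite{Bukh}. Its proof adapts the minimization idea of Petridis \cite{Pet} and the fibring inequality of \cite{GGMT}. The codes use polynomial constellations as in \cite{MGMK}, layering as in \cite{SJVJS}, and random projections as in compressed sensing \cite{WV}.

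Section II gives the model and Section III the preliminaries. Section IV states and proves the main theorem. Section V evaluates it for several classes of channels, Section VI treats $K$ users, and Section VII concludes.

\section{System Model}
Receiver $i\in\{1,2,3\}$ wants the message of transmitter $i$ and observes
\[
Y_i=\sum_{j=1}^3h_{ij}X_j+Z_i .
\]
The noise is white Gaussian with unit variance, and each transmitter has average power $P\ge4$. The real matrix $H=(h_{ij})$ is fixed and known, with $1/B\le|h_{ij}|\le B$. Logarithms are to base two. We study the gap
\[
\Delta=\tfrac32n-C_{sum},\qquad n=\tfrac12\log P .
\]
The letter $C$ and the constants in $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $B$, unless stated otherwise. The letters $A,A',A_1,\dots$ denote sufficiently large constants of the same kind.

Scaling rows and columns brings $H$ to the form
\begin{equation}\label{normal}
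\begin{pmatrix}g_1&1&1\\1&g_2&1\\1&t&g_3\end{pmatrix},\qquad
t=\frac{h_{13}h_{21}h_{32}}{h_{12}h_{23}h_{31}},\quad
g_1=\frac{h_{11}h_{23}}{h_{13}h_{21}},\quad
g_2=\frac{h_{22}h_{13}}{h_{12}h_{23}},\quad
g_3=\frac{h_{33}h_{21}}{h_{23}h_{31}} .
\end{equation}
We call $t$ the cycle ratio. The class studied in \cite{SJVJS} is $t\in\Q$.

\section{Entropy and Polynomial Preliminaries}
For a random vector $V\in\R^N$ with finite second moment, and a real \emph{level} $\tau$, put
\[
I_\tau(V)=\tfrac1N I(V;V+2^{-\tau}Z),\qquad [V]_\tau=\lfloor2^\tau V\rfloor ,
\]
where $Z$ is standard Gaussian. The \emph{increment} of $V$ on $[\tau,\tau']$ is $I_{\tau'}(V)-I_\tau(V)$. Primes on random variables denote independent copies. We write $v(x)=-\log|x|$ and
\[
d(V|W)=I_n(V+W)-I_n(W),
\]
where $V$ and $W$ are taken independent.

\begin{lem}\label{ent}
a) $I_\tau(xV)=I_{\tau-v(x)}(V)$, and the increment on $[\tau,\tau']$ lies in $[0,\tau'-\tau]$.

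b) $I_\tau(V)=\frac1NH([V]_\tau)+O(1)$. If $\E|W|^2=O(N4^{-a})$, then $\frac1NH([W]_\tau)\le(\tau-a)^++O(1)$.

c) For independent $V,W$ we have $I_\tau(V)\le I_\tau(V+W)\le I_\tau(V)+I_\tau(W)$. Every increment of $V+W$ is at least the corresponding increment of $V$.

d) $d$ satisfies the triangle inequality and is subadditive in its first argument. It does not increase when an independent summand is added to its second argument. If $|x|=O(1)$, then $d(xV|xW)\le d(V|W)+O(1)$.
\end{lem}
\begin{IEEEproof}
We have $NI_\tau(V)=h(V+2^{-\tau}Z)-h(2^{-\tau}Z)$, and (a) follows by data processing. Part (b) holds because an integer vector of mean square $Nx^2$ has entropy at most $N(\log(1+x)+O(1))$. Parts (c) and (d) follow from the inequality $h(U+V+W)+h(W)\le h(U+W)+h(V+W)$ for independent summands \cite{KM}. For increments, take $U$ to be the extra noise between the two levels. The last assertion uses (a) and the fact, from (c), that $d$ increases with $n$.
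\end{IEEEproof}

Let $J_i$ be the interference at receiver $i$ in the channel \eqref{normal}. The sum capacity is the supremum of $\frac1N\sum_iI(X_i^N;Y_i^N)$ over $N$ and independent inputs satisfying the power constraint \cite{Ahl,WSV}. By Lemma \ref{ent}(a), scaling changes it by $O(1)$. Hence
\begin{equation}\label{multi}
C_{sum}=\sup\sum_i\bigl[I_n(g_iX_i+J_i)-I_n(J_i)\bigr]+O(1),
\end{equation}
where the supremum is over $N$ and independent $X_j\in\R^N$ with $\E|X_j|^2\le N$.

The \emph{size} of a polynomial $u\in\Z[T]$ is
\[
\ell(u)=1+\deg u+\log\|u\|_1,\qquad \ell(0)=1,
\]
where $\|u\|_1$ is the sum of the absolute values of its coefficients. The size $\ell(r)$ of $r\in\Q(T)$ is the least value of $\max\{\ell(p),\ell(q)\}$ with $r=p/q$. We consider only $r$ that are finite at $t$, and write $v(u)$ for $v(u(t))$. A \emph{prime} is a nonconstant irreducible element of $\Z[T]$. The Mahler measure $M(u)$ is multiplicative and satisfies $M(u)\le\|u\|_2\le\|u\|_1\le2^{\deg u}M(u)$ \cite{Bug}. Consequently the sizes of the prime factors of $u\ne0$ sum to $O(\ell(u))$, and every divisor of $u$ has size $O(\ell(u))$.

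\begin{lem}\label{poly}
Let $\pi\in\Z[T]$ be primitive of degree $D\ge1$, and let $k,R$ be positive integers.

a) If $u$ is coprime to $\pi$, then $\min\{v(\pi),v(u)\}\lesssim D\,\ell(u)+\ell(\pi)\deg u$.

b) Among integer polynomials of degree less than $k$ with coefficients in $[-R,R]$, at most $2^{O(k)}(1+R/M(\pi))^{(k-D)^+}$ are multiples of $\pi$.

c) If $k\ge D$, these polynomials occupy at most $(2\|\pi\|_1)^k(2R+1)^D$ classes modulo $\pi$.
\end{lem}
\begin{IEEEproof}
a) The resultant is a nonzero integer of the form $a\pi+bu$. The coefficients of $a,b$ are minors of the Sylvester matrix, so are at most $\|\pi\|_1^{\deg u}\|u\|_1^D$. Evaluate at $t$.

b) Each Gram--Schmidt vector of $\pi,T\pi,\dots,T^{k-D-1}\pi$ is $\pi$ times a monic real polynomial, so has length at least $M(\pi)$. Thus cubes of side $M(\pi)$ in this frame, centered at the multiples, are disjoint. They lie in a $(k-D)$-dimensional ball of radius $(R+M(\pi))\sqrt k$. Compare volumes.

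c) To one representative of each class, add all $\pi z$ with $\deg z<k-D$ and coefficients of $z$ in $[-R,R]$. The sums are distinct and have coefficients at most $2R\|\pi\|_1$. Counting them gives the bound.
\end{IEEEproof}

\section{Three User IC: The Capacity Gap}
Choose any prime $\chi$ that maximizes $\min\{n,v(\chi)\}/\ell(\chi)$, and put
\[
c=\ell(\chi),\qquad s=\min\{n,v(\chi)\},\qquad m=\lfloor n/s\rfloor,\qquad \rho=n-ms .
\]
The maximum exists and is $\gtrsim1$, as is seen from $T-a$ with $a$ the integer nearest to $t$. Define
\[
\sigma_i(r)=v(g_i-r(t)),\qquad \Gamma(w,\sigma)=\bigl(2\min\{\sigma,w\}-w\bigr)^+ .
\]
Thus $\sigma_i(r)$ is the number of bits to which $r(t)$ approximates $g_i$, and $\Gamma(w,\sigma)$ is positive when this exceeds half of a window of $w$ levels. Finally, let
\begin{equation}\label{Phi}
\Phi=mc+\sup_{i,r}\frac{\Gamma(n,\sigma_i(r))}{\ell(r)}
+\sup_{i,r}\frac{m\,[\Gamma(\rho,\sigma_i(r))+\Gamma(s-\rho,\sigma_i(r))]}{\ell(r)+mc}.
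\end{equation}

\begin{thm}\label{main}
There is a constant $C$, depending only on $B$, such that for every $H$ and every $P\ge4$,
\[
C^{-1}\Phi-C\ \le\ \tfrac34\log P-C_{sum}\ \le\ C\,\Phi .
\]
The upper bound on the gap is achieved with equal rates.
\end{thm}

We first record a consequence of the choice of $\chi$. Factoring into primes shows that, with $\Lambda_0=Cs/c$,
\begin{equation}\label{L0}
\min\{n,v(u)\}\le\Lambda_0\,\ell(u)\qquad(u\ne0).
\end{equation}
Let $\mathcal B_k$ be the set of $2^{k^2}$ polynomials of degree less than $k$ with integer coefficients in $[0,2^k)$. Their values at $t$ are at most $2^{O(k)}$ in magnitude, so some nonzero difference has $v\ge k^2-O(k)$. Taking $k=\lfloor\sqrt n\rfloor$ in \eqref{L0}, and enlarging $C$ if needed, we get
\begin{equation}\label{dir}
\Lambda_0\ge\sqrt n,\qquad mc=O(\sqrt n).
\end{equation}

\subsection{Converse}
\emph{Balancing the Inputs:} Take inputs within $1$ of the supremum in \eqref{multi}. Write $x_i=I_n(X_i)$, $y_i=I_n(g_iX_i+J_i)$ and $z_i=I_n(J_i)$. Up to $O(1)$, we have $y_i\le n$, $y_i-z_i\le x_i$ and $z_i\ge\max_{j\ne i}x_j$. Hence, again up to $O(1)$,
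\[
\tfrac32n-\Delta\le\sum x_i,\qquad
\sum x_i+\max x_i-\min x_i\le\sum z_i\le\tfrac32n+\Delta .
\]
So $L=\Delta+C$ is at least $1$ for a suitable $C$. Moreover all $x_i,z_i$ equal $n/2+O(L)$, and all $y_i$ equal $n+O(L)$. We must show that $\Phi=O(L)$.

The two interfering terms at any receiver are within $O(L)$ of each other for $d$, in both directions. With $X=X_1$, Lemma \ref{ent}(d) shows that $d(X_j|X)$ and $d(tX|X)$ are $O(L)$. Since $y_i\le I_n(g_iX+X')+d(g_iX_i|g_iX)+d(J_i|X)$, we obtain for $0\le\tau\le n$
\begin{equation}\label{fill}
I_\tau(g_iX+X')\ge\tau-O(L),\qquad I_\tau(X)\ge\tfrac\tau2-O(L),\qquad I_n(X)\le\tfrac n2+O(L).
\end{equation}

\begin{lem}\label{dil}
For every $p\in\Z[T]$ we have $d(p(t)X|X)=O(\ell(p)L)$.
\end{lem}
\begin{IEEEproof}
Let $\ell=\ell(p)$ and $\tilde X=X+2^{-n}Z$. We work with random vectors that carry side information, and write $\hh$ for the conditional differential entropy divided by $N$. Sums are formed from independent copies and keep all their side information. Put
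\[
\mathcal TW=W_1+W_2-W_3+tW_4,\qquad \Psi(W)=\hh(\mathcal TW)-\hh(W)\ge0,
\]
where the $W_j$ are copies of $W$. The functional $\Psi$ is invariant under scaling. The pair $(W_1+W_3,W_2+W_3)$ gives the Ruzsa inequality $\hh(W_1-W_2)+\hh(W)\le2\hh(W_1+W_2)$. Hence $d(-X|X)=O(L)$, and so $\Psi(\tilde X)=O(L)$.

For independent $W,V$, let $V^\circ$ be $V$ with $W+V$ and the side information of $W$ revealed in addition. The chain rule gives $\hh(W)+\hh(V)=\hh(W+V)+\hh(V^\circ)$. Apply the same identity to $\mathcal TW$ and $\mathcal TV$, and condition further on the four sums $W_j+V_j$. Subtracting gives
\begin{equation}\label{fib}
\Psi(W+V)+\Psi(V^\circ)\le\Psi(W)+\Psi(V).
\end{equation}

Let $k=\lceil4\ell\rceil$. Choose side information $U$ that minimizes $\Psi(\tilde X|U)+I(\tilde X;U)/(N\ell)$ to within $4^{-k}$, and let $X_*$ be $\tilde X$ with this side information. Comparison with constant $U$ gives $\Psi(X_*)=O(L)$ and $I(\tilde X;U)=O(N\ell L)$. For $V=aX_*$ with $a\ne0$, passing to $V^\circ$ reveals a further $N[\hh(W+aX_*)-\hh(W)]$ bits about $\tilde X$. Minimality and \eqref{fib} therefore give
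\[
\Psi(W+aX_*)\le\Psi(W)+\frac{\hh(W+aX_*)-\hh(W)}{\ell}+4^{-k}.
\]
Now $\mathcal T^jX_*$ is a sum of $4^j$ dilates of $X_*$, one of them with coefficient $1$. Add the others to it one at a time. For $G_j=\hh(\mathcal T^jX_*)-\hh(X_*)$ and $j\le k$, this yields
\[
G_{j+1}-G_j=\Psi(\mathcal T^jX_*)\le G_j/\ell+O(L).
\]
As $G_0=0$, we get $G_k=O(\ell L)$.

Write $p(t)=a_1+\dots+a_q$, where $q=\|p\|_1\le2^\ell$ and each $a_\alpha$ has the form $\pm t^j$ with $j\le\ell-1$. Each such coefficient occurs at least $2^{3\ell}$ times in $\mathcal T^kX_*$. We can therefore select disjoint subsums $a_\alpha\Sigma_\alpha$, where each $\Sigma_\alpha$ is a sum of $q$ copies of $X_*$. The entropy of a sum of copies is concave in their number. So a fresh copy of $X_*$ satisfies $\hh(\Sigma_\alpha+X_*)-\hh(\Sigma_\alpha)\le G_k/q$.

Use the same fresh copy for every $\alpha$. Given all side information, the $q$ observations $\Sigma_\alpha+X_*$ have independent noises, so together they carry at most $NG_k$ bits about it. Data processing gives
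\[
\hh(X_*'+p(t)X_*)\le\hh(\mathcal T^kX_*+p(t)X_*)\le\hh(X_*)+2G_k .
\]
Removing the side information of the two summands on the left costs at most $2I(\tilde X;U)/N=O(\ell L)$. Removing the noise from the second summand can only lower the entropy. This proves the lemma.
\end{IEEEproof}

\begin{lem}\label{win}
Let $x\in\R$ satisfy $\sigma=v(g_i-x)\ge0$, and let $V=xX+X'$. For $0\le a\le b\le n$,
\[
\min\{\sigma,b-a\}-\tfrac{b-a}2\le\bigl[I_a(X)-\tfrac a2\bigr]+\bigl[I_b(V)-\tfrac b2\bigr]+O(L).
\]
\end{lem}
\begin{IEEEproof}
We describe $g_iX+X'=V+(g_i-x)X$ at level $b$ in three steps, counting entropy per coordinate up to $O(1)$. The pair $[X]_a,[X']_a$ costs $2I_a(X)$. It determines $[V]_a$ up to $O(1)$ bits, so $[V]_b$ then costs at most $I_b(V)-I_a(V)\le I_b(V)-I_a(X)$. Finally $[(g_i-x)X]_b$ costs at most $(b-a-\sigma)^+$. By \eqref{fill}, the total is at least $b-O(L)$.
\end{IEEEproof}

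\begin{lem}\label{cop}
If $u_1,u_2$ are coprime in $\Q[T]$ and have size at most $\ell$, then $\min\{v(u_1),v(u_2),n\}\le C\ell L$.
\end{lem}
\begin{IEEEproof}
Call the minimum $\tau$. We may assume $\tau\ge A\ell$, so both polynomials are nonconstant. Write the constant $g_1$ as $a_1u_1+a_2u_2$, with real polynomials $a_1,a_2$ of degree less than $\ell$. Rounding the coefficients of $a_1,a_2$ turns this expression into some $p\in\Z[T]$. The polynomial $g_1-p$ is a combination of at most $2\ell$ terms $T^ju_1$, $T^ju_2$ with coefficients in $[-1,1]$. Hence $\ell(p)=O(\ell)$ and $\sigma_1(p)\ge\tau-O(\ell)$.

Put $V=p(t)X+X'$. We claim that $I_\tau(V)\le\tau/2+O(\ell L)$. For $\tau=n$ this is Lemma \ref{dil}. Otherwise, say $\tau=v(u_1)$. Lemmas \ref{ent} and \ref{dil} give
\[
I_\tau(V)+I_{n-\tau}(X)-O(1)\le I_n(V+u_1(t)X'')\le n/2+O(\ell L),
\]
and the claim follows from \eqref{fill}. Lemma \ref{win} on $[0,\tau]$ now gives $\tau=O(\ell L)$.
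\end{IEEEproof}

\emph{The First Term:} By \eqref{dir} we may assume $L\le\sqrt n/A$, so that $s/c\gtrsim AL$. Let $k=\lfloor n/(A'L)\rfloor$, with $A$ much larger than $A'$. Then $c\le k$, and $k/L$ is as large as we wish. Suppose $u$ is coprime to $\chi$ and has size $O(k)$. Apply Lemma \ref{cop} to $u$ and $\chi^{\lceil\ell(u)/c\rceil}$. Both $n$ and the value of $v$ on this power exceed the bound of the lemma, so $v(u)\le CLk$.

It follows that elements of $\mathcal B_k$ that differ modulo $\chi^j$ have values at least $2^{-(j-1)s-O(Lk)}$ apart. This holds for $j=1$ always, and for all $j$ if $s<n$. By Lemma \ref{poly}(b), the logarithm of the number of classes is at least $k\min\{k,jc/C\}-O(k)$. All values lie in an interval of length $2^{O(k)}$. Therefore
\[
\min\{k,jc/C\}\le(j-1)s/k+O(L).
\]
Taking $j=1$ gives $c=O(L)$, which suffices if $s=n$. Otherwise choose $j$ so that $jc$ is about a large constant times $L$. Then $s/c\gtrsim k$, and $mc\le cn/s=O(L)$.

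\emph{The Second Term:} Fix $i$ and $r=p/q$ in lowest terms, and put $\ell=\ell(r)$ and $\sigma=\sigma_i(r)$. Both quotients in \eqref{Phi} are at most $n/\ell$ and vanish for $\sigma\le0$. So assume $\sigma>0$ and $n\ge A\ell L$. Then $|r(t)|=O(1)$, whence $v(p)\ge v(q)-O(1)$, and Lemma \ref{cop} gives $v(q)\le C\ell L$. For $V=r(t)X+X'$, Lemma \ref{dil} yields
\begin{equation}\label{Vn}
I_n(V)\le I_n(p(t)X+q(t)X')+v(q)^+\le n/2+O(\ell L).
\end{equation}
Lemma \ref{win} on $[0,n]$ gives $\Gamma(n,\sigma)=O(\ell L)$.

\emph{The Third Term:} If $s=n$, this is at most the second term. Otherwise $\varepsilon=\chi(t)$ has $v(\varepsilon)=s$. Partition $[0,n]$ into two families of windows,
\begin{equation}\label{windows}
[js,js+\rho]\quad(0\le j\le m),\qquad [js+\rho,(j+1)s]\quad(0\le j<m).
\end{equation}
Let $W$ be $X$ or $V$. Lemmas \ref{dil} and \ref{ent}(d) give $d(\varepsilon W|W)=O(cL)$. On any window, the increment of $W+\varepsilon W'$ is at least that of $W$. It is also at least the increment of $W$ on the preceding window of the same family. Summing over windows, the decreases in the increments of $W$ along either family total $O(cL)$. Thus every increment is at least the first one of its family, less $O(cL)$.

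For $W=X$, compare the first and last windows of length $\rho$. By \eqref{fill},
\[
I_\rho(X)\le I_n(X)-I_{n-\rho}(X)+O(cL)\le\rho/2+O(cL).
\]
For $W=V$, summing over all windows gives $I_n(V)\ge mI_s(V)+I_\rho(V)-O(mcL)$. Put $\zeta=(c+\ell/m)L$. By \eqref{fill} and \eqref{Vn}, we get $I_s(V)\le s/2+O(\zeta)$. Comparing increments on $[\rho,s]$ then gives
\[
I_\rho(V)\le I_\rho(X)+I_s(V)-I_s(X)\le\rho/2+O(\zeta).
\]
Lemma \ref{win} on $[0,\rho]$ and on $[\rho,s]$ shows that $\Gamma(\rho,\sigma)+\Gamma(s-\rho,\sigma)=O(\zeta)$. This completes the converse.

\subsection{Achievability}
A \emph{tile} is a finitely supported random variable $S\in[-1,1]$, with an assigned \emph{load} $f$ and \emph{overhead} $\kappa\ge1$. We use the following terms.
\begin{itemize}
\item The tile is \emph{aligned} if $I_n(S+S'+tS'')\le f+O(\kappa)$.
\item It is \emph{$\nu$-separated} if it is uniform on $2^f$ points at mutual distance at least $2^{-\nu}$.
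\item A \emph{ratio} of the tile is a quotient of two differences of its points. The \emph{accuracy} of a ratio $x$ for user $i$ is $v(g_i-x)$.
\end{itemize}
A \emph{mixture} is a finite family of tiles with weights $\omega>0$. Its load and overhead are $\sum\omega f$ and $\sum\omega\kappa$. Its profiles are
\[
\phi(\tau)=\sum\omega I_\tau(S),\qquad \Theta_i(\tau)=\sum\omega I_\tau(g_iS+S')\ge\phi(\tau).
\]
If $S$ is $\nu$-separated and all its ratios have accuracy at most $\sigma$ for user $i$, then
\begin{equation}\label{two}
I_\tau(g_iS+S')\ge f+I_{\tau-\sigma}(S)-O(1)\qquad(\tau\ge\nu).
\end{equation}
Indeed, $[g_iS+S']_\tau$ confines $S$ to an interval of length $2^{\sigma-\tau}$, and together with $S$ it determines $S'$. So it leaves at most $f-H([S]_{\tau-\sigma})+O(1)$ of the $2f$ bits in $(S,S')$ undetermined.

\begin{lem}\label{pack}
Let $\lambda\ge1$. Suppose a mixture of aligned tiles has load at most $n/2$ and overhead $O(\lambda)$, and that $\Theta_i(\tau)\ge\tau-O(\lambda)$ for all $i$ and $0\le\tau\le n$. Then all users can achieve rate $n/2-O(\lambda)$.
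\end{lem}
\begin{IEEEproof}
\emph{Encoding Strategy:} Transmitter $j$ forms a vector $\mathbf S_j\in\R^Q$ from $\lceil\omega N\rceil$ independent copies of each tile. Its input is $X_j=G\mathbf S_j$, where the common $N\times Q$ matrix $G$ has independent $\mathcal N(0,1/Q)$ entries. We may average powers and rates over $G$, by concatenating blocks with different matrices.

\emph{Decoding Strategy:} Each receiver treats the interference in a block as noise, as in \eqref{multi}. Its noiseless signal is $Gy$, where $y\in\R^Q$ has independent coordinates. Let $\xi=|y-y'|/\sqrt Q$. Apply Jensen's inequality to the output log-density, and integrate over the noise and $G$. This gives
\[
N\,\E_GI_n(Gy)\ge-\E_y\log\E_{y'}(1+4^n\xi^2)^{-N/2}-O(N).
\]
The inner expectation is at most
\[
2^{-nN}+\sum_{\tau=0}^{\lfloor n\rfloor}2^{-N(n-\tau-1)}\Pr\nolimits_{y'}(\xi\le2^{-\tau}),
\quad\text{where}\quad
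\Pr\nolimits_{y'}(\xi\le2^{-\tau})\le\prod_{k=1}^Q\E_{y_k'}2^{1-4^\tau(y_k-y_k')^2}.
\]
The $k$th factor, divided by the probability of the cell $[y_k]_\tau$, has expectation $O(1)$. So the mean of its logarithm is at most $-I_\tau(y_k)+O(1)$. Also $I_\tau(y_k)\ge I_\tau(g_iS+S')$ for the corresponding tile. As $N\to\infty$, the law of large numbers gives $\E_GI_n(Gy)\ge n-O(\lambda)$.

Quantizing the interference at level $n$ before applying $G$ causes an error of mean square at most $N4^{-n}$. By Lemma \ref{ent}(b) and alignment, $\E_GI_n(J_i)\le n/2+O(\lambda)$. Subtracting proves the lemma.
\end{IEEEproof}

\emph{Choice of Tiles:} The \emph{square tile} of order $k\ge2$ is $S=2^{-Ck}a(t)$, with $a$ uniform on $\mathcal B_k$. It has load $k^2$ and overhead $k$. It is aligned, because $S+S'+tS''$ takes at most $(3\cdot2^k)^{k+1}$ values. The next proof extracts a prime power factor, as in Gelfond's method \cite{Bug}.

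\begin{lem}\label{sq}
Suppose $\Lambda\ge k$, and $v(u)\le\Lambda\ell(u)$ for all nonzero $u$ of size at most $4k$. Then the square tile of order $k$ is $C\Lambda k$-separated, its ratios have the form $r(t)$ with $\ell(r)\le3k$, and
\[
I_\tau(S)\ge k^2\min\{1,\tau/(C\Lambda k)\}-O(k).
\]
\end{lem}
\begin{IEEEproof}
Differences of elements of $\mathcal B_k$ have size at most $3k$, which gives the first two claims. Put $j=\lfloor\tau/(A\Lambda)\rfloor$. It remains to show that $H([S]_\tau)\ge jk-O(k)$ when $1\le j<k$. Note that $\tau\ge Ajk$. Call a nonzero difference $u$ \emph{small} if $v(u)\ge\tau/2$. Two polynomials with the same $[S]_\tau$ have a small difference. If no small difference has degree less than $j$, then $[S]_\tau$ and the higher coefficients determine the lowest $j$ coefficients, and we are done.

Otherwise let $u_0$ be small with $\deg u_0<j$. The weights $\mu(\psi)=k\deg\psi+j\ell(\psi)$ of its prime factors sum to $O(jk)$. So one factor has $v(\psi)\gtrsim A\mu(\psi)$. By Lemma \ref{poly}(a), the part of $u_0$ coprime to $\psi$ has $v\le C\mu(\psi)\le\tau/4$. Hence the least power $\pi=\psi^b$ with $v(\pi)\ge\tau/4$ divides $u_0$. It has size at most $4k$, so the hypothesis gives $\ell(\pi)\ge Aj/4$. Since $\deg\pi<j$, the number $\eta=\log M(\pi)$ satisfies $j\le\eta\le2k$.

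Let $\beta=\min\{k,\lfloor\eta\rfloor\}$ and $k'=\lceil jk/\beta\rceil\le k$. Fix all digits of $a$ except the lowest $\beta$ bits of its lowest $k'$ coefficients. Every small difference that remains is a multiple of $\pi$. For otherwise its part coprime to $\psi$ would have $v\ge\tau/4$. As $v(\psi)\ge\tau/(4b)$, Lemma \ref{poly}(a) would give
\[
\tau\lesssim b\,(k\deg\psi+k'\ell(\psi))\lesssim jk+k'\eta\lesssim jk,
\]
which is false. By Lemma \ref{poly}(b), each value of $[S]_\tau$ now comes from at most $2^{O(k)}$ of the $2^{k'\beta}\ge2^{jk}$ choices.
\end{IEEEproof}

The second kind of tile uses $\chi$. Let $D=\deg\chi$. For real $k$ with $c\le k\le s/(Ac)$, put $\beta=\lceil kc/D\rceil$. The \emph{algebraic tile} of order $k$ is $S=2^{-\beta-Cc}a(t)$, where $a$ has degree less than $D$ and independent uniform integer coefficients in $[0,2^\beta)$. It has load $D\beta\asymp kc$ and overhead $c$. A \emph{stack} of $m'$ layers at offset $\tau_0\ge0$ is
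\[
2^{-\tau_0-1}\sum_{0\le j<m'}\chi(t)^jS_j ,
\]
where the $S_j$ are independent copies of $S$. It has load $m'D\beta$ and overhead $m'c$.

\begin{lem}\label{alg}
The algebraic tile is $Ckc$-separated, and
\[
I_\tau(S)\ge D\beta\min\{1,(\tau-Cc^2)/(Ckc)\}-O(c).
\]
Each of its ratios is within $2^{-s+O(kc)}$ of some $r(t)$ with $\ell(r)=O(k)$. A stack is aligned if $\tau_0+m's\ge n$.
\end{lem}
\begin{IEEEproof}
Fix all but the top $\beta'$ bits of each coefficient. Differences then have the form $2^{\beta-\beta'}u$, and Lemma \ref{poly}(a) gives $v(u)\lesssim D\beta'+c^2$, since this bound is below $s$. So these $D\beta'$ bits are resolved at level $C(D\beta'+c^2)$. This proves the first two claims.

Consider a ratio $p(t)/q(t)$, where $p,q$ are differences, and write $M=M(\chi)$. If $\log M\le A'D$, then $\beta=O(k)$ and we take $r=p/q$. Otherwise $c\asymp\log M$ and $2\|\chi\|_1\le M^{1.2}$. By Lemma \ref{poly}(b), the polynomials of degree less than $k'$ with coefficients in $[0,\lfloor M\rfloor)$ occupy at least $M^{0.9k'}$ classes modulo $\chi$. For pairs $u_1,u_2$ of them, Lemma \ref{poly}(c) shows that $u_1p-u_2q$ occupies at most $M^{1.2k'}2^{O(kc)}$ classes. Take $k'$ to be a large multiple of $k$. Two incongruent pairs then collide. Subtracting them gives
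\[
u_1p-u_2q=\chi z,
\]
with $u_1,u_2$ of size $O(k)$ and not both divisible by $\chi$. Since $\chi\nmid q$, we have $\chi\nmid u_1$. Lemma \ref{poly}(a) bounds $v(q)$ and $v(u_1)$ by $O(kc)$, and $|z(t)|\le2^{O(kc)}$. Thus $r=u_2/u_1$ has the required properties.

For alignment, let $\chi_D$ be the leading coefficient of $\chi$, taken positive. Multiplication by $t$ creates one term $xt^D$ in each layer, with $0\le x<2^\beta$. Two divisions with remainder give $x=x_0+\chi_Dx_1$, where $0\le x_1\le2^\beta/\|\chi\|_1$ and $x_0$ ranges over $2^{O(c)}$ values. Now
\[
\chi_Dx_1T^D=x_1\chi-x_1(\chi-\chi_DT^D),
\]
and the term $x_1\chi$ is a carry into the next layer. Given the numbers $x_0$, each layer of the interference therefore has $D$ coefficients of magnitude $O(2^\beta)$. The carry out of the last layer contributes at most $2^{-\tau_0-m's}\le2^{-n}$. Lemma \ref{ent}(b) completes the proof.
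\end{IEEEproof}

\emph{Filling One Window:} Tiles of large order have little overhead. If $g_i$ has a good approximation, we add tiles too small to contain that approximation as a ratio.

\begin{lem}\label{one}
Let $\lambda\ge1$, $e\ge0$, $k_0=2+e/\lambda$ and $w\ge A(\lambda+e)$. Suppose the following hold for all sizes $\ell(r)$ and orders $k$ up to a fixed small multiple of $w/\lambda$.
\begin{itemize}
\item[(i)] $\sigma_i(r)\le w/2+\lambda\ell(r)+e$.
\item[(ii)] If $\sigma_i(r_1),\sigma_i(r_2)\ge w/4-1$, then $|r_1(t)-r_2(t)|\le2^{-0.9w}$.
\item[(iii)] For $k\ge k_0$ there is a mixture $\mathcal M_k$ of $C\lambda k$-separated tiles, with load $1$ and overhead $O(1/k)$. Its ratios are within $2^{-0.9w}$ of values $r(t)$ with $\ell(r)\le Ck$, and
$\phi(\tau)\ge\min\{1,(\tau-Ce)/(C\lambda k)\}-O(1/k)$.
\end{itemize}
Then a combination of the $\mathcal M_k$ has load $w/2$ and overhead $O(\lambda)$, and satisfies, for every $i$,
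\[
\Theta_i(\tau)\ge\tau-O(\lambda+e)\quad(0\le\tau\le w),\qquad \Theta_i(0.7w)\ge w-O(\lambda).
\]
\end{lem}
\begin{IEEEproof}
Let $k_*=w/(A'\lambda)$, with $A\ge2A'$. Let $\ell_i$ be the least size of an $r$ with $\sigma_i(r)\ge w/4-1$. Put $\delta_i=\lambda\ell_i+e+2$ if $\ell_i\le Ck_*$, and $\delta_i=0$ otherwise. Then $\delta_i\le w/100$. By (i) and (ii), all ratios in $\mathcal M_k$ with $k\le k_*$ have accuracy at most $w/2+\delta_i$ for user $i$.

For each $i$ with $2Ck_0\le\ell_i\le Ck_*$, include $\mathcal M_{\ell_i/(2C)}$ with load $\delta_i'=\delta_i$. Its overhead is $O(\lambda)$, and its ratios have accuracy at most $w/4$ for user $i$. For the other users put $\delta_i'=0$. In all cases $\delta_i-\delta_i'=O(\lambda+e)$. Complete the load to $w/2$ with $\mathcal M_{k_*}$, again at overhead $O(\lambda)$.

All orders used satisfy $C\lambda k\le w/10$. For $\tau\le w/2$, the claim follows from $\Theta_i\ge\phi$. For $\tau\ge w/2$, inequality \eqref{two} gives
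\[
\Theta_i(\tau)\ge\frac w2+\delta_i'+\Bigl(\frac w2-\delta_i'\Bigr)
\min\Bigl\{1,\frac{(\tau-w/2-\delta_i-Ce)^+}{w/10}\Bigr\}-O(\lambda),
\]
which implies both assertions.
\end{IEEEproof}

We now prove $\Delta=O(\Phi)$ in three cases. The constants $A_2,A_3,A_4,A_5$ are chosen in this order, and $A_1$ is chosen last.

\emph{Case 1: $s\le A_1\Phi c$.} Take $w=n$, $e=0$ and $\lambda=\Lambda_0+\Phi=O(\Phi)$. If $n<A\lambda$ there is nothing to prove. Condition (i) follows from the second term of \eqref{Phi}. In (ii), write $r_j=p_j/q_j$ in lowest terms, with sizes $O(\ell)$. Then $u=p_1q_2-p_2q_1$ has $v(u)\ge w/4-O(\ell)$, so $u=0$ by \eqref{L0}. For (iii), use the square tile of order $\lfloor k\rfloor$. Lemma \ref{sq} applies with $\Lambda=\lambda$, since $k\le n/\lambda\le\lambda$ by \eqref{dir}. Lemmas \ref{one} and \ref{pack} finish this case.

In the remaining cases $s>A_1\Phi c\ge A_1c^2$. Lemma \ref{poly}(a) gives
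\begin{equation}\label{liou}
v(u)\le Cc\,\ell(u)\qquad\text{if }\chi\nmid u\text{ and }Cc\,\ell(u)<s .
\end{equation}
This implies (ii) whenever $\lambda\ge c$ and $s\ge0.99w$. Indeed, the polynomial $u$ above must be divisible by $\chi$, so $v(u)\ge s-O(\ell)$. Also $v(q_j)\le Cc\ell$, because $v(q_j)\le v(p_j)+O(1)$ and one of $p_j,q_j$ is coprime to $\chi$.

Let $c'=\lfloor c/C\rfloor$ be small enough that $\chi$ divides no nonzero polynomial of size at most $4c'$. By \eqref{liou}, Lemma \ref{sq} applies to orders $2\le k\le c'$ with $\Lambda=Cc$.

\emph{Case 2: $s>A_1\Phi c$ and $n-s\le A_5\Phi c$.} Take $w=n$, $e=0$ and $\lambda=A_5\Phi$. Conditions (i) and (ii) hold as above. For $k\le c'$, square tiles give (iii). For $k>c'$, take the algebraic tile of order $\max\{k,c\}=O(k)$, as a one layer stack at offset $n-s\le\lambda c$. It is aligned and has the required separation and ratios. Per unit load, its profile is at least
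\[
\min\{1,(\tau-C\lambda c)/(Ckc)\}-O(1/k).
\]
If $c'<2$, then $c=O(1)$ and this suffices. Otherwise give a share $c'/(2k)$ of the load to the square tile of order $c'$. This adds overhead $O(1/k)$. It supplies the profile required in (iii) for $\tau\le2C\lambda c$, and the algebraic tile supplies it from there until both tiles are resolved. Lemmas \ref{one} and \ref{pack} finish this case.

\emph{Case 3: $s>A_1\Phi c$ and $n-s>A_5\Phi c$.} Put $\lambda=\Phi/m\ge c$ and $e=\Phi c$. Consider each of the lengths $w=\rho$ and $w=s-\rho$ that exceeds $A_2e$. The third term of \eqref{Phi} gives $\Gamma(w,\sigma_i(r))\le\lambda\ell(r)+e$, and hence (i). Algebraic tiles give (iii), since $k_0\ge c$ and $c^2\le e$. Take the mixture of Lemma \ref{one} and multiply its weights by $1-A_2e/w$. Then stack each tile, using $m+1$ layers at offset $0$ for $w=\rho$, and $m$ layers at offset $\rho$ for $w=s-\rho$.

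The stacks are aligned and have total overhead $O(\Phi)$. Their total load is $n'/2$, where $n'$ is the sum of $(w-A_2e)^+$ over the windows \eqref{windows}. Thus $0\le n-n'\le3A_2me$. By Lemma \ref{ent}(c), we may bound the increment of a stack on each of its windows using only the layer that starts there. The profile $\Theta_i^0$ of the stacks therefore satisfies
\begin{align}
\Theta_i^0(\tau)&\ge\tau-\min\{\tau,CA_2e\}-CA_2e\tau/s-O(\Phi),\label{top}\\
\Theta_i^0(\tau)&\ge n'-(n-\tau)-O(\Phi).\label{bot}
\end{align}
For \eqref{top}, at most $2(1+\tau/s)$ windows have begun by level $\tau$, and each loses $O(A_2e)$. For \eqref{bot}, suppose $\tau$ lies $x$ levels into a window of length $w>A_2e$. Up to $O(\lambda)$, none of that window's contribution is missing if $x\ge0.7w$. Otherwise the missing part is at most $(1-A_2e/w)(w-x+Ce)\le w-x$. Each later window accounts for at most its length in $n'$.

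To repair the loss in \eqref{top}, we add two square tiles.
\begin{itemize}
\item The first has order $c'$ and total load $F_1=A_3e$.
\item The second has order $k_2=\lfloor n/(A\Lambda_0)\rfloor$ and total load $F_2=A_4me$. Lemma \ref{sq} applies to it with $\Lambda=\Lambda_0$.
\end{itemize}
Here $k_2+1\asymp mc$. If $k_2<2$, then $me=O(\Phi)$, and \eqref{top} already suffices for Lemma \ref{pack}. If $c'<2$, then $e=O(\Phi)$, and we omit the first tile and put $F_1=0$. The added tiles have overhead $O(\Phi)$ and are $(n/10)$-separated.

Their ratios have size $O(mc)$, so satisfy $\Gamma(w,\sigma)=O(e)$ for both window lengths. If $m\ge2$, use the longer length, which lies in $[s/2,n/2]$. If $m=1$, use $\rho=n-s\in(A_5e,n/2)$. In either case every accuracy is at most $n/4+O(e)\le0.3n$.

Scale the weights of the stacks by $\theta=(n-2F_1-2F_2)/n'$, so that the total load is $n/2$. Our choice of constants gives $0\le1-\theta\le2.1F_2/n<1$. For $\tau\ge0.45n$, inequalities \eqref{two} and \eqref{bot} give
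\[
\Theta_i(\tau)\ge2F_1+2F_2+\theta\,(n'-(n-\tau))-O(\Phi)\ge\tau-O(\Phi).
\]
Now let $\tau\le0.45n$, and ignore errors $O(\Phi)$. The first square tile contributes $F_1\min\{1,\tau/(Cc^2)\}\ge\min\{\tau,CA_2e\}$. The second contributes
\[
F_2\min\{1,10\tau/n\}\ge2.2F_2\tau/n\ge(1-\theta)\tau+CA_2e\tau/s,
\]
because $F_2/n\ge A_4e/(2s)$. With \eqref{top}, this again gives $\Theta_i(\tau)\ge\tau-O(\Phi)$. Lemma \ref{pack} completes the proof of Theorem \ref{main}. \hfill$\blacksquare$

\begin{rem}
The two user bounds \cite{ETW} give $R_i+R_j\le n+O(1)$ for $i\ne j$. Time sharing between our equal rate point and the single user points comes within $O(\Phi)$ of this polytope. So $\Phi$ also measures its distance from the capacity region.
\end{rem}

\begin{rem}
The third term of \eqref{Phi} cannot be dropped. Let $s$ be large, $t=1+2^{-s}$ and $n=s^{4/3}$. Lemma \ref{poly}(a) shows that $\chi=\pm(T-1)$. There are $2^{O(\ell^2)}$ rational functions of size at most $\ell$. A union bound therefore lets us choose all $g_i$ within $2^{-s}$ of $1$ so that the second term is $O(\sqrt n)$. The first term is $O(n^{1/4})$. But $r=1$ makes the third term, and hence the gap, of order $n^{3/4}$.
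\end{rem}

\section{Comparing Capacity with Its Degrees of Freedom Approximation}
Theorem \ref{main} identifies exactly the channels for which $\frac34\log P$ is a constant gap approximation.

\begin{cor}\label{const}
For a fixed fully connected $H$, we have $C_{sum}=\frac34\log P+O(1)$ as $P\to\infty$ if and only if $t$ is algebraic and there is a constant $C_H$ such that
\[
|g_i-r(t)|\ge2^{-C_H\ell(r)}\qquad\text{for all $i$ and $r$}.
\]
\end{cor}
\begin{IEEEproof}
If $\Phi$ is bounded, then so are $m$ and $c$. Only finitely many $\chi$ occur, and $s\to\infty$, so one of them vanishes at $t$. The second term of \eqref{Phi} shows that each $\sigma_i(r)$ is finite, and evaluating it at $n=\sigma_i(r)$ gives the inequality. Conversely, if $t$ is algebraic, then $\chi$ is its minimal polynomial for large $n$. Hence $s=n$, and $\Phi\le c+2C_H$.
\end{IEEEproof}

By Liouville's inequality, the condition holds whenever $t$ and the $g_i$ are algebraic and no $g_i$ lies in $\Q(t)$. It fails for every choice of direct gains if $t$ is transcendental. For each fixed algebraic $t$, and in particular throughout the class of \cite{SJVJS}, the second term of \eqref{Phi} alone determines the order of the gap.

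\begin{cor}
For almost every $H$, we have $\Delta\asymp\sqrt{\log P}$ for large $P$, with constants depending on $H$.
\end{cor}
\begin{IEEEproof}
Let $\psi$ be a prime of size $\ell$. Wherever $v(\psi)\ge A\ell^2$, Lemma \ref{poly}(a) shows that its derivative has magnitude at least $2^{-O(\ell^2)}$. These $t$ therefore have measure at most $2^{-(A-O(1))\ell^2}$. By the Borel--Cantelli lemma, almost every $H$ satisfies $v(\psi)\le C_H\ell(\psi)^2$ for all primes. In the same way, $\sigma_i(r)\le C_H\ell(r)^2$ for all $r$. With \eqref{dir}, the first bound gives $mc\asymp s/c\asymp\sqrt n$. The third term of \eqref{Phi} is at most $s/c$. Only $r$ with $\ell(r)\gtrsim\sqrt n$ contribute to the second term, which is therefore $O(\sqrt n)$.
\end{IEEEproof}

The same square root governs sums of transcendental dilates of finite sets \cite{KL,CL}.

\section{Generalizations to $K$ User Channels}
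Consider a fully connected IC with $K\ge3$ users, and let $\mathcal D_{sum}=\limsup_{P\to\infty}C_{sum}/n$. Scale rows and columns so that the gains on a spanning tree of the bipartite graph of cross links equal $1$. Call the other cross gains $t_1,\dots,t_b$ and the direct gains $g_i$. Define size in $b$ variables using total degree. Let $\ell(H)$ be the least value of $\max\{\ell(p),\ell(q)\}$ such that some $g_i$ equals $p(t_1,\dots,t_b)/q(t_1,\dots,t_b)$. Put $\ell(H)=\infty$ if there is no such relation.

\begin{thm}\label{dof}
For every fully connected $H$, with constants depending only on $K$,
\[
\frac K2-\mathcal D_{sum}\asymp\frac1{\ell(H)} .
\]
\end{thm}
\begin{IEEEproof}
The magnitudes of the gains enter below only through additive terms independent of $n$. Put $L=Kn/2-C_{sum}+C_H$. The balancing argument holds for $K$ users. Following the tree, it gives $d(X_j|X)=O(L)$, $d(t_aX|X)=O(L)$ and \eqref{fill}. Lemma \ref{dil} holds with $\mathcal TW=W_1+W_2-W_3+\sum_at_aW_{3+a}$. If $g_i=p(t)/q(t)$ is a relation of size $\ell(H)$, then
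\[
n-O(L)\le I_n(p(t)X+q(t)X')+v(q)^+\le n/2+O(\ell(H)L)+v(q)^+ .
\]
Letting $n\to\infty$ proves the converse.

For achievability we make the counting argument of \cite{GSJBS} quantitative. Let $\mathcal R_j$ be the set of values of polynomials with degree less than $j$ in each variable and integer coefficients in $[0,2^j)$. Put $F(j)=\log|\mathcal R_j|\ge j$. Since $\mathcal R_{2j}$ is a sum of $2^{b+1}$ dilates of $\mathcal R_j$, we have $F(2j)\le2^{b+1}F(j)$. So for every integer $j_0\ge K$, some $j\in[j_0,2j_0]$ satisfies $F(j+K)\le(1+O(1/j_0))F(j)$.

Use one tile, uniform on a scaled copy of $\mathcal R_j$, with weight $\omega=n/(2F(j))$. The interference lies in the corresponding copy of $\mathcal R_{j+K}$. If $j_0\le\ell(H)/C$, each sum $g_i\mathcal R_j+\mathcal R_j$ is direct. Then $\Theta_i(\tau)\ge n-O(\omega)$ beyond a level independent of $n$. The proof of Lemma \ref{pack} gives every user the rate $n/2-O(n/j_0)$ for large $n$. Take $j_0\asymp\ell(H)$, or let $j_0\to\infty$ if $\ell(H)=\infty$. For bounded $\ell(H)$ the claim is trivial.
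\end{IEEEproof}

In particular, $K/2$ degrees of freedom are attained exactly when no $g_i$ lies in $\Q(t_1,\dots,t_b)$. For fully connected channels, this removes the exceptional set in \cite{GSJBS}.

\section{Conclusions}
Theorem \ref{main} gives the order of the capacity gap of every fully connected three user Gaussian IC at every power. Layered algebraic constellations attain this order, which supports the suggestion made in \cite{SJVJS}. Corollary \ref{const} characterizes the channels with a bounded gap, and Theorem \ref{dof} gives the corresponding law for degrees of freedom with any number of users. The gap is determined up to a factor, and we have not optimized the constants. The exact constants, gains whose magnitudes scale with $P$, and the finite power law for $K>3$ are not settled here.

\end{document}
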